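\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,color,framed}
\definecolor{shadecolor}{rgb}{0.92,0.92,0.88}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Universality of characteristic polynomials of $\beta$-ensembles:\\
Fisher--Hartwig asymptotics and the maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

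\begin{abstract}
\noindent We compute the large $n$ asymptotics, constant included, of averages of products of real powers of characteristic polynomials in the bulk of one-cut $\beta$-ensembles, for every $\beta>0$. This proves, for positive weights, the Fisher--Hartwig formulas conjectured by Forrester and Frankel on the line and on the circle. We also show that the maximum of the centered logarithm of the characteristic polynomial over a bulk interval is $\sqrt{2/\beta}\,(\log n-\frac34\log\log n)$ up to a tight error, as predicted by Fyodorov and Simm for the GUE. Both results come from an inequality that exchanges macroscopic pieces of two different log-gases.
\end{abstract}

\section{Introduction}

Universality is the principle that the fine statistics of a large random matrix remember its symmetry class and little else. The characteristic polynomial is a severe test of this principle, since its logarithm receives comparable contributions from all scales between the mean spacing and the width of the spectrum. It is also the observable through which random matrices model the moments \cite{KS,BrH} and the large values \cite{FHK} of the Riemann zeta function.

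For unitary ensembles, averages of products and ratios of characteristic polynomials are small determinants built from orthogonal polynomials. Strahov and Fyodorov \cite{SF} derived universal bulk limits from these formulas. Bertola and Cafasso \cite{BC} showed that the limits at the soft and hard edges are the matrix Airy and Bessel functions. Such formulas require integer powers and $\beta=2$. We ask what remains universal, in the bulk, when both restrictions are dropped. There are two ensembles, each defined for all $\beta>0$.
\begin{itemize}
\item \underline{Line:} points $\lambda_1,\dots,\lambda_n\in\R$ with density proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_j e^{-\frac{\beta n}2V(\lambda_j)}.
\]
For $\beta=1,2,4$ they are the eigenvalues of an invariant matrix $M$. We assume that $V$ is real analytic, that $V(x)/\log|x|\to+\infty$, and that $V$ is \emph{one-cut regular}. This means that the equilibrium measure $\mu$ is supported on $[-1,1]$, that its density $\rho$ is $\sqrt{1-x^2}$ times a strictly positive function, and that the effective potential $V_{\rm eff}(x)=\frac12V(x)-\int\log|x-y|\,d\mu(y)-\text{const}$, normalized to vanish on $[-1,1]$, is positive elsewhere.
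\item \underline{Circle} (C$\beta$E): points $t_1,\dots,t_n\in\R/\Z$ with density proportional to $\prod_{i<j}|\sin\pi(t_i-t_j)|^\beta$. Here $\mu$ is Lebesgue measure.
\end{itemize}
Let $\nu$ be the counting measure of the points minus $n\mu$, let $\nu(f)=\int f\,d\nu$, and denote averages by $\av\cdot$. The centered logarithm of the characteristic polynomial is, respectively,
\[
\cL_n(x)=\nu\big(\log(x+i0-\cdot)\big),\qquad \cL_n(t)=\sum_j\log\big(1-e^{2\pi i(t-t_j)}\big).
\]
Its imaginary part is $\pi$ times a centered counting function. Two conjectures describe this field.

The first concerns its exponential moments at several points. For $\beta=2$ these are Toeplitz or Hankel determinants with Fisher--Hartwig singularities, whose asymptotics are known \cite{Wi,DIK,Kr,BWW,Ch}. Forrester and Frankel \cite{FF} conjectured the analogous formulas for all $\beta$, for the circular and Gaussian ensembles. Integer powers in the classical ensembles can be reached by duality \cite{DL}. For general $V$ there is a central limit theorem for $\cL_n$ \cite{BMP}, and ratios at microscopic distances are analyzed in \cite{BH}. One singularity on the circle is given by Morris' integral (see \cite{BNR}): for complex $\omega$ with $\Re\omega>-1$,
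\begin{equation}\label{morris}
\av{e^{\Re\omega\cL_n(t)}}_{{\rm C}\beta{\rm E}}=\Upsilon_n(\omega):=\prod_{k=0}^{n-1}\frac{\Gamma(1+\frac{\beta k}2)\,\Gamma(1+\frac{\beta k}2+\Re\omega)}{|\Gamma(1+\frac{\beta k}2+\frac\omega2)|^2}\sim\Upsilon(\omega)\,n^{|\omega|^2/2\beta}.
\end{equation}
Here and below $\Re\omega\cL$ means $\Re(\omega\cL)$.

The second conjecture concerns the maximum. It is due to Fyodorov, Hiary and Keating \cite{FHK} on the circle and to Fyodorov and Simm \cite{FS} for the GUE. Put
\[
\mathfrak m_n=\sqrt{2/\beta}\,\big(\log n-\tfrac34\log\log n\big).
\]
Chhaibi, Madaule and Najnudel \cite{CMN} proved that for the C$\beta$E
\begin{equation}\label{cmn}
\sup_{t\in\R/\Z}\Re\alpha\cL_n(t)-\mathfrak m_n\quad\text{is tight, for }\alpha\in\{1,i,-i\},
\end{equation}
and Paquette and Zeitouni \cite{PZ} obtained convergence in law. On the line the leading order is known \cite{LP,BLZ}, and the second order term has been found for tridiagonal models including the Gaussian ensembles \cite{AZ}. To our knowledge tightness was open even for the GUE.

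Our main results are the next two theorems. For a function $f$ on $[-1,1]$ we write $f(\cos\theta)=\sum_{k\ge0}f_k\cos k\theta$. On the circle, $\hat f_k$ are the Fourier coefficients.

\begin{shaded}
\begin{theorem}\label{thmFH}
Let $\beta>0$, let $f$ be real, smooth and bounded, and let $\omega_1,\dots,\omega_m$ be complex numbers with $\Re\omega_r>-1$.

{\rm(a) Line.} Let $x_r=\cos\theta_r$, $0<\theta_r<\pi$, be distinct, and let $w=f+\sum_r\Re\omega_r\log(x_r+i0-\cdot)$. Then
\begin{gather*}
\av{e^{\nu(w)}}=(1+o(1))\,e^{\mathcal S}\prod_{r=1}^m\Upsilon_n(\omega_r)\big(2\pi\rho(x_r)\sin\theta_r\big)^{|\omega_r|^2/2\beta},\\
\mathcal S=\sum_{k\ge1}\Big[\frac{kw_k^2}{4\beta}-\sum_r\frac{|\omega_r|^2}{2\beta k}+\Big(\frac14-\frac1{2\beta}\Big)k\,w_k(\log\rho)_k\Big].
\end{gather*}

{\rm(b) Circle.} Let $\tau_r\in\R/\Z$ be distinct, and let $w=f+\sum_r\Re\omega_r\log(1-e^{2\pi i(\tau_r-\cdot)})$. Then
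\[
\av{e^{\nu(w)}}=(1+o(1))\,e^{\mathcal S}\prod_{r=1}^m\Upsilon_n(\omega_r),\qquad
\mathcal S=\sum_{k\ge1}\Big[\frac{2k|\hat w_k|^2}\beta-\sum_r\frac{|\omega_r|^2}{2\beta k}\Big].
\]
\end{theorem}
\end{shaded}

The condition $\Re\omega_r>-1$ is necessary for the averages to be finite. For $f=0$ and real exponents $\gamma_r>-1$ the series can be summed. With $\log\rho_*=(\log\rho)_0$, part (a) becomes
\begin{multline}\label{roots}
\av{\prod_r|\det(x_r-M)|^{\gamma_r}}\sim\prod_{r<s}\big(2|x_r-x_s|\big)^{-\gamma_r\gamma_s/\beta}\\
\times\prod_r\Upsilon(\gamma_r)\,e^{\gamma_rn\int\log|x_r-y|d\mu(y)}\big(\pi n\rho(x_r)\big)^{\frac{\gamma_r^2}{2\beta}}\Big(\frac{\rho(x_r)}{\rho_*}\Big)^{\gamma_r(\frac1\beta-\frac12)},
\end{multline}
where $\det(x-M)$ stands for $\prod_j(x-\lambda_j)$. The constant $\Upsilon$ does not depend on $V$. For the GUE, \eqref{roots} is Krasovsky's formula \cite{Kr}.

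\begin{shaded}
\begin{theorem}\label{thmmax}
Let $\beta>0$, $\alpha\in\{1,i,-i\}$, and let $I\subset(-1,1)$ be a compact interval of positive length. For the ensemble on the line, the sequence
\[
\sup_{x\in I}\Re\alpha\cL_n(x)-\mathfrak m_n
\]
is tight. The same holds for the C$\beta$E on every arc of positive length.
\end{theorem}
\end{shaded}

Behind these statements is a form of universality that involves a positive fraction of the spectrum at once.

\begin{theorem}\label{thmcont}
Let $I\subset(0,1)$ be a compact interval. Let $P_n$ be the law of those unfolded points $\mu((-\infty,\lambda_j])$ that lie in $I$, and $Q_n$ the law of the C$\beta$E points in $I$. For each $\varepsilon>0$ there is $C$ such that, for large $n$ and all events $E$,
\[
P_n(E)\le C\,Q_n(E)+\varepsilon,\qquad Q_n(E)\le C\,P_n(E)+\varepsilon .
\]
\end{theorem}

\begin{remark}
We do not treat the edges, multi-cut potentials or complex valued weights, and we do not identify the limit law in Theorem \ref{thmmax}.
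\end{remark}

Changes of variables compare one-cut potentials with each other \cite{Jo,Sh,BFG}, but cannot turn an interval into a circle. We take instead one configuration from each ensemble and exchange their contents in a window, interpolating particle positions near its ends. Convexity of $-\log$ shows that the exchange costs a bounded amount of energy, which depends only on macroscopic fluctuations. A four function inequality of Pr\'ekopa--Leindler type then compares the averages. After conditioning both ensembles on the same noisy observation of these fluctuations, the cost tends to zero.

Several ingredients have precedents. Four function inequalities go back to \cite{AD}; see \cite{Ga,HKS} for relatives of ours. Interpolation of labelled particles was used for the log-gas in \cite{EHL}. The noisy observation is the idea of stochastic localization \cite{El}. Separating a singularity into a local and a smooth factor was done for $\beta=2$ in \cite{BF}.

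\section{Finite $n$ measures and changes of variables}

Throughout, $n$ is large, $C$ and $c$ are positive constants independent of $n$, and $\av{F;\Omega}=\av{F\mathbf 1_\Omega}$. A \emph{window} is a compact interval in $(0,1)$. We need labelled versions of the two ensembles.

\smallskip\noindent\underline{Line.} Label the points increasingly and define the height $h(x)=n\mu((-\infty,x])-\#\{j:\lambda_j\le x\}$. On $(-1,1)$ we also use the unfolded coordinate $t=\mu((-\infty,x])$, in which $\mu$ is Lebesgue measure. Fix a bounded open interval $O\supset[-1,1]$ and a small closed neighborhood $S\subset O$ of $[-1,1]$. Test functions are the elements of $C_c^\infty(O)$, and $\|\nu\|_k$ is the $H^{-k}(O)$ norm.

\smallskip\noindent\underline{Lifted circle.} Consider increasing sequences $(t_j)_{j\in\Z}$ with $t_{j+n}=t_j+1$. Put $h(t)=nt-\max\{j:t_j\le t\}$ and $\bar h=\int_0^1h$. Give $(t_1,\dots,t_n)$ the density proportional to
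\[
\prod_{i<j}|\sin\pi(t_i-t_j)|^\beta\,e^{-\bar h^2/2v}.
\]
Relabelling changes $\bar h$ by an integer. So the law of the unlabelled points has a density proportional to $\sum_{k}e^{-(\bar h+k)^2/2v}$ with respect to the C$\beta$E. This density lies in $[1-\eta,1+\eta]$, where $\eta\le\frac12$ is as small as we wish if $v$ is large. We keep $v$ fixed until the end of Section \ref{secFH}. Test functions are smooth $f$ with periodic derivative. We set $\nu(f)=\int_0^1f'h$, which agrees with the earlier definition for periodic $f$, and $\|\nu\|_k=\|h\|_{H^{1-k}}$.

\smallskip
On the lifted circle $\bar h$ is Gaussian and $h-\bar h=\frac1\pi\Im\cL_n$. The product formula for $\Gamma$ gives $\Upsilon_n(ia)\le e^{Ca^2\log n}$ for all real $a$. A union bound over the points $j/n$, together with the monotonicity of $nt-h(t)$, gives
\begin{equation}\label{circtail}
\P(\sup|h|>D)\le Cn\,e^{-cD^2/\log n},\qquad D\ge1 .
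\end{equation}

In both models $h(t_j)=nt_j-j$. For a window $J$, let $\Omega(J,D)$ be the event that $|h|\le D$ on $J$, that $\|\nu\|_{20}\le D$ and, on the line, that all points lie in $S$. The following estimates are discussed in Appendix \ref{appA}.

\begin{lemma}\label{apriori}
{\rm(i)} On the line, some point lies outside $S$ with probability at most $e^{-cn}$.

{\rm(ii)} On the line, let $R^2\ge Cn\log n$. Outside an event of probability $e^{-cR^2}$ we have $n\sum_jV_{\rm eff}(\lambda_j)\le R^2$, and $|\nu(f)|\le R$ for all $1$-Lipschitz $f$ supported in $O$. In that case $\|\nu\|_2\le CR$, and $|h|\le C\sqrt{nR}$ on any given window.

{\rm(iii)} In both ensembles, the conditional density of one unordered point given the others is at most $Cn^2$ on any given window.
\end{lemma}

On the line define
\[
(f,g)=\frac1{2\beta}\sum_{k\ge1}kf_kg_k,\qquad \mathsf m(f)=\Big(\frac\beta2-1\Big)(f,\log\rho).
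\]
On the circle put $\mathsf m=0$ and $(f,g)=\frac2\beta\sum_{k\in\Z}|k|\hat f_k\overline{\hat g_k}$ for periodic $f,g$. The function $f(t)=t$ is declared orthogonal to periodic functions, with $(f,f)=v$.

Each test function $f$ has an associated vector field $X$. On the line, write $\partial X(x,y)=\frac{X(x)-X(y)}{x-y}$. By \cite[Lemma 3.2]{BFG} (see also \cite{BLS}) there is $X\in C_c^\infty(O)$, linear in $f$, such that
\begin{equation}\label{master}
\beta\Big[\tfrac12V'(x)X(x)-\int\partial X(x,y)\,d\mu(y)\Big]=f(x)+\text{const}\qquad\text{on }S.
\end{equation}
On $[-1,1]$ it is given by $(\rho X)(\cos\theta)=\frac1{\pi\beta}\sum_kf_k\sin k\theta$. On the circle, for periodic $f$, let $X$ be the mean zero solution of $\beta\,{\rm p.v.}\!\int\pi\cot\pi(t-s)X(s)\,ds=f(t)+\text{const}$. For $f(t)=t$ let $X=v$. In both models
\[
\|X\|_{C^j}\le C_j\|f\|_{C^{j+2}},\qquad (f,g)=\int g'X\,d\mu .
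\]
Let $T$ apply the map ${\rm id}+X/n$ to every point, and let $p$ be the density of the model. The next lemma is Johansson's computation \cite{Jo}.

\begin{lemma}\label{transport}
Let $k\ge2$ and $N_f:=1+\|f\|_{C^{2k+6}}\le cn$. For all configurations (contained in $S$, on the line),
\[
\log\frac{(p\circ T)\det DT}{p}=-\nu(f)+\mathsf m(f)-\tfrac12(f,f)+O(e),\qquad \nu(f)\circ T=\nu(f)+(f,f)+O(e),
\]
where $e=N_f(N_f+\|\nu\|_k)^2/n$.
\end{lemma}
\begin{proof}
On the line the logarithm equals
\[
\frac\beta2\sum_{i,j}\log\Big(1+\frac{\partial X(\lambda_i,\lambda_j)}n\Big)+\Big(1-\frac\beta2\Big)\sum_j\log\Big(1+\frac{X'(\lambda_j)}n\Big)-\frac{\beta n}2\sum_j\big[V(T\lambda_j)-V(\lambda_j)\big].
\]
Expand to second order and write the counting measure as $n\mu+\nu$. The term of order $n$ vanishes by the equilibrium identity $\iint\partial Y\,d\mu\,d\mu=\int V'Y\,d\mu$. Three terms of order one remain. The first is $-\nu(f)$, by \eqref{master}. The second is $(1-\frac\beta2)\int X'd\mu=\mathsf m(f)$. The third is
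\[
-\frac\beta4\Big[\iint(\partial X)^2d\mu\,d\mu+\int V''X^2d\mu\Big]=-\frac12\int f'X\,d\mu,
\]
where we differentiated \eqref{master} and used the equilibrium identity with $Y=XX'$. All other terms are $O(e)$. On the circle one expands $\log|\sin|$ in the same way and uses $\bar h\circ T=\bar h+\int X+\nu(X)/n$. The second formula is Taylor's theorem.
\end{proof}

\begin{corollary}\label{normtail}
On the line, $\P(\|\nu\|_{20}>R)\le e^{-cR^2}+e^{-cn}$ for $\log^2n\le R\le n^{4/5}$.
\end{corollary}
\begin{proof}
Let $\Omega_0$ be the event that all points lie in $S$ and $\|\nu\|_2\le C\sqrt{n\log n}$. Its complement has probability at most $e^{-cn}$. The ratio in Lemma \ref{transport} has average one. Hence, taking $k=2$,
\[
\av{e^{\pm s\nu(f)};\Omega_0}\le e^{Cs^2+Cs\log n}\qquad\text{for }\|f\|_{C^{10}}\le1,\ 1\le s\le cn .
\]
Expanding in a trigonometric basis gives, for configurations in $S$ (and on the circle),
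\begin{equation}\label{series}
\|\nu\|_k\le C\sum_{j\ge1}j^{-2}|\nu(e_j)|\quad\text{with test functions }\|e_j\|_{C^{k-2}}\le1 .
\end{equation}
By convexity of the exponential, $\av{e^{s\|\nu\|_{20}};\Omega_0}$ satisfies a bound of the same form. Apply Markov's inequality with $s$ a small multiple of $R$.
\end{proof}

\section{The gluing inequality}

Let $A$ and $B$ be two models, each of them the line or the lifted circle. Let $I\Subset J_0\Subset J_1\Subset J$ be windows, each in the interior of the next. Choose a smooth $\vartheta$ with values in $[0,\frac\pi2]$, equal to $0$ near $I$ and to $\frac\pi2$ outside $J_0$. Put $\chi=\cos^2\vartheta$. Choose $\psi\in C_c^\infty(J)$ equal to $1$ near $J_0$. For real $x,y$ define
\begin{equation}\label{glue}
\hat x=x-\int_y^x\chi,\qquad\hat y=y+\int_y^x\chi .
\end{equation}
Both lie between $x$ and $y$, and both are nondecreasing in each variable. For vectors we apply \eqref{glue} to each coordinate.

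\begin{lemma}\label{four}
Let $f_1,\dots,f_4\ge0$ be integrable Borel functions on $\R^d$ such that, for all $x,y$,
\[
f_1(x)f_2(y)\le f_3(\hat x)f_4(\hat y)\prod_j\cos^2\big(\vartheta(x_j)-\vartheta(y_j)\big).
\]
Then $\int f_1\int f_2\le\int f_3\int f_4$.
\end{lemma}
\begin{proof}
Let $d=1$, and assume $\int f_1,\int f_2>0$. Let $x(r),y(r)$, $0<r<1$, be the quantile functions of the normalized densities $f_1,f_2$. Then $f_1(x)x'=\int f_1$ and $f_2(y)y'=\int f_2$ almost everywhere. By Cauchy--Schwarz,
\[
\hat x'\hat y'=\big(x'\sin^2\vartheta(x)+y'\cos^2\vartheta(y)\big)\big(x'\cos^2\vartheta(x)+y'\sin^2\vartheta(y)\big)\ge x'y'\cos^2\big(\vartheta(x)-\vartheta(y)\big).
\]
Since $\hat x(r)$ and $\hat y(r)$ are monotone,
\[
\int f_3\int f_4\ge\Big(\int_0^1\sqrt{f_3(\hat x)\hat x'\,f_4(\hat y)\hat y'}\,dr\Big)^2\ge\int f_1\int f_2 .
\]
For $d>1$, fix the last coordinates and apply the statement in dimension $d-1$. The four marginals then satisfy the hypothesis in dimension one.
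\end{proof}

Let $D\le n^{4/5}$, and let $x$ and $y$ be configurations of $A$ and $B$ in $\Omega(J,D)$. Call a label $j$ \emph{active} if $j/n\in J_1$. For such labels the unfolded positions lie in $J$ and satisfy $|nx_j-j|\le D$, $|ny_j-j|\le D$. Apply \eqref{glue} to the active labels and leave the other points where they are. This preserves the order. It produces a configuration $\hat x$ of $A$ and a configuration $\hat y$ of $B$. Their heights are exchanged on $I$:
\[
h_{\hat x}=h_y,\qquad h_{\hat y}=h_x\qquad\text{on }I,
\]
and nothing changes outside an $O(D/n)$-neighborhood of $J_0$. Put
\[
H=\psi h,\qquad U=H_x-H_y ,
\]
and let $\|\cdot\|_{-k}$ be the $H^{-k}(\R/\Z)$ norm. Note that $\|H\|_{-k}\le C\|\nu\|_k$. The densities $p_A,p_B$ are taken in the unfolded coordinate for the active points.

\begin{proposition}\label{energy}
Let $k\ge2$ and $1\le R\le D\le n^{4/5}$. If $x,y\in\Omega(J,D)$ both satisfy $\|\nu\|_k\le R$, then
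\[
\log\frac{p_A(\hat x)p_B(\hat y)\prod_j\cos^2(\vartheta(x_j)-\vartheta(y_j))}{p_A(x)p_B(y)}\ge-CR\|U\|_{-k}-CD^{7/3}n^{-1/3}.
\]
\end{proposition}
\begin{proof}
The logarithm of the product of cosines is $O(D^2/n)$. Put $\ell=(D/n)^{1/3}$. Fix a smooth even function $b$ supported in $[-1,1]$, nonincreasing on $\R_+$, with $b(0)=1$ and nonnegative Fourier transform. A normalized convolution square of an even unimodal bump will do. Split
\[
\log|t|=k_\ell(t)-w_\ell(|t|),\qquad w_\ell(s)=\int_s^\infty b(r/\ell)\,\frac{dr}r .
\]
Then $w_\ell(s)=0$ for $s\ge\ell$, and $0\le w_\ell''(s)\le C/s^2$. The function $k_\ell$ is smooth, with $|k_\ell''|\le C\ell^{-2}$ and $\|k_\ell'''\|_{L^1}\le C\ell^{-2}$. Since $k_\ell'(t)=(1-b(t/\ell))/t$, the Fourier transform of $k_\ell''$ is $\pi|\xi|(1-\mathsf b([-|\xi|,|\xi|]))$, where $\mathsf b$ is a probability measure. So $k_\ell''$ is positive definite.

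\emph{Step 1: change of the density.} In either model, as a function of the points near $J_0$, the logarithm of the density is
\[
\frac\beta2\sum_{i\ne j}\mathcal K(t_i,t_j)-\beta n\sum_j\int\mathcal K(t_j,s)\,d\mu(s)
\]
plus a fixed smooth one-body term (line) or minus $\bar h^2/2v$ (circle). Here $\mathcal K$ is the logarithmic interaction, and $\mathcal K(t,s)-\psi(s)\log|t-s|$ is smooth for $t$ near $J_0$ and $s$ anywhere. Because $\mu$ is Lebesgue measure on $J$, the integral $\int w_\ell(|t-s|)\,d\mu(s)$ does not depend on $t$. Also $\psi\nu=-H'+\psi'h$, and $\psi'$ vanishes near $J_0$. Hence a motion of the points near $J_0$ that changes the counting measure by $\sigma$ changes $\log p$ by
\begin{equation}\label{change}
-\beta\,\Delta\!\sum_{i<j}w_\ell(t_j-t_i)-\beta\iint k_\ell(t-s)H'(s)\,ds\,d\sigma(t)+\frac\beta2\iint k_\ell(t-s)\,d\sigma(t)\,d\sigma(s)+\int g\,d\sigma .
\end{equation}
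Here $\Delta$ denotes the increment and $H$ refers to the configuration before the motion. The function $g$ is a fixed smooth function plus pairings of fixed smooth kernels with $\nu$ (including $\bar h$) and $\sigma$.

\emph{Step 2: short distances.} For active $i<j$ let $s=x_j-x_i$ and $s'=y_j-y_i$. Let $a$ and $a'$ be the averages of $\chi$ over $[x_i,x_j]$ and $[y_i,y_j]$. The new gaps are
\[
\hat s=(1-a)s+a's',\qquad\hat s'=as+(1-a')s' ,
\]
so $\hat s+\hat s'=s+s'$. Apply Cauchy--Schwarz twice, parametrizing both intervals linearly by $r\in[0,1]$:
\[
\sqrt{\frac{\hat s\hat s'}{ss'}}\ge\sqrt{aa'}+\sqrt{(1-a)(1-a')}\ge\int_0^1\cos\big(\vartheta(x_i+rs)-\vartheta(y_i+rs')\big)dr\ge1-C\frac{D^2}{n^2}.
\]
Let $\delta_{ij}=w_\ell(\hat s)+w_\ell(\hat s')-w_\ell(s)-w_\ell(s')$. If the new gaps lie between the old ones, then $\delta_{ij}\le0$ by convexity. Otherwise $\delta_{ij}$ is the integral of $w_\ell''$ against a nonnegative weight. Comparing with $-\log$, we get $\delta_{ij}\le C\log(ss'/\hat s\hat s')\le CD^2/n^2$. Only pairs with $j-i\le n\ell+2D$ contribute. So the first terms of \eqref{change} for the two models sum to at least $-C\ell D^2$.

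\emph{Step 3: long distances.} Let $\sigma_A,\sigma_B$ be the changes of the two counting measures. We have $\sum_j\int_{y_j}^{x_j}f'\chi=\int f'\chi\,(h_x-h_y)$. Taylor's theorem therefore gives
\begin{equation}\label{linear}
\int f\,d\sigma_B=\int f'\chi U+O\Big(\|f''\|_\infty\frac{D^2}n\Big),\qquad
\int f\,d\sigma_A=-\int f'\chi U+O\Big(\|f''\|_\infty\frac{D^2}n\Big).
\end{equation}
In particular all derivatives of $g$ are $O(R+D^2/n)$, and the last terms of \eqref{change} are $O(R\|U\|_{-k}+D^3/n)$.

Each of $\sigma_A,\sigma_B$ is the derivative of a function bounded by $2D$. In the two middle terms of \eqref{change} we may thus apply \eqref{linear} to functions with $\|f''\|_\infty\le CD\ell^{-2}$. Write $Q_\kappa(f,g)=\iint\kappa(t-s)f(t)g(s)\,dt\,ds$ and take $\kappa=k_\ell''$. Up to $O(D^3/n\ell^2)$, the middle terms of the two models sum to
\[
\beta Q_\kappa(\chi U,H_x)-\beta Q_\kappa(\chi U,H_y)-\beta Q_\kappa(\chi U,\chi U)=\beta Q_\kappa\big(\chi U,(1-\chi)U\big).
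\]
For every even kernel $\kappa$, with $\tilde U=U\sin\vartheta\cos\vartheta$,
\begin{equation}\label{ims}
Q_\kappa\big(\chi U,(1-\chi)U\big)=Q_\kappa(\tilde U,\tilde U)+\frac12\iint\kappa(t-s)\sin^2\big(\vartheta(t)-\vartheta(s)\big)U(t)U(s)\,dt\,ds .
\end{equation}
The first term on the right is nonnegative. In the second we may replace $k_\ell''(t-s)$ by $-(t-s)^{-2}$, with an error $O(\ell D^2)$. The kernel is then smooth, so the integral is $O(\|U\|_{-k}^2)=O(R\|U\|_{-k})$. Finally, $\ell D^2=D^3/n\ell^2=D^{7/3}n^{-1/3}$.
\end{proof}

\begin{corollary}\label{swap}
Let $F_1,F_2\ge0$ be functions of $h|_I$, and let $G\ge0$ be a function of the labelled points of $A$ outside $J$. With $k,R,D$ as above and $\Omega'=\Omega(J,D)\cap\{\|\nu\|_k\le R\}$,
\[
\av{F_1G;\Omega'}_A\av{F_2;\Omega'}_B\le\exp\big(CR^2+CD^{7/3}n^{-1/3}\big)\av{F_2G}_A\av{F_1}_B .
\]
\end{corollary}
\begin{proof}
Fix the inactive points of both configurations. Apply Lemma \ref{four} in the active coordinates to $p_AF_1G\mathbf 1_{\Omega'}$, $p_BF_2\mathbf 1_{\Omega'}$, $p_AF_2G$ and $p_BF_1$, the last one multiplied by the exponential factor. The hypothesis holds by Proposition \ref{energy}. Then integrate over the inactive points.
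\end{proof}

\subsection{Rigidity}

Gluing transfers the tail bound \eqref{circtail} from the circle to the line. Sharper estimates can be found in \cite{BMP}; the following one suffices here.

\begin{proposition}\label{rigid}
On the line, for every window $I$, we have $\P(\Omega(I,n^{4/5})^c)\le e^{-cn}$ and
\[
\P\big(\Omega(I,D)^c\big)\le Ce^{-D^{6/5}}\qquad\text{for }n^{1/10}\le D\le n^{4/5}.
\]
\end{proposition}
\begin{proof}
The first bound is Lemma \ref{apriori}. We lower $D$ by factors $n^{1/100}$, in a bounded number of steps. Suppose the claim holds for all windows at the level $D'=\min(Dn^{1/100},n^{4/5})$. Take $J\Supset I$ and $R=D^{3/4}$. Apply Corollary \ref{swap} at the level $D'$, with $k=20$, $B$ the lifted circle, $G=F_2=1$, and $F_1$ the indicator of $\{\sup_I|h|>D\}$. By \eqref{circtail}, $\P_B(\Omega')\ge\frac12$. Since $D'^{7/3}n^{-1/3}\le D^2n^{1/50-1/15}$, we get
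\[
\P_A\big(\sup\nolimits_I|h|>D,\ \Omega'\big)\le Cn\exp\big(CD^{3/2}+CD^2n^{1/50-1/15}-cD^2/\log n\big)\le e^{-D^{6/5}}.
\]
The complement of $\Omega'$ is controlled by the induction hypothesis and Corollary \ref{normtail}.
\end{proof}

We now introduce the local part of a Fisher--Hartwig weight. Let $\delta=1/\log n$. Let $\tau=(\tau_1,\dots,\tau_m)$ depend on $n$ and converge to a vector of distinct points of $(0,1)$. Fix a smooth cutoff $\zeta$, equal to $1$ near $0$ and with very small support. In the unfolded coordinate put
\[
\phi_r(t)=\zeta(t-\tau_r)\,\Re\omega_r\big[\log(\tau_r-t+i0)-\log(\tau_r-t+i\delta)\big],\qquad F_r=e^{\nu(\phi_r)},\qquad F_\tau=\prod_rF_r .
\]
The $\phi_r$ are supported in disjoint windows, and $\|\phi_r\|_{L^1}\to0$. The case $m=0$, $F_\tau=1$ is allowed.

\begin{lemma}\label{weights}
In either model, let $\|f\|_{C^{46}}\le\log^Cn$ and $W=F_\tau e^{\nu(f)}$. Then, uniformly in $f$:

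{\rm(i)} $\av{W;\Omega(J,n^{1/10})^c}\le e^{-n^{1/9}}$ for every window $J$, and $\av W\le e^{n^{1/9}}$.

{\rm(ii)} With $\tau'_r=T^{-1}(\tau_r)$, where $T$ is the map associated with $f$,
\[
\av W=(1+o(1))\exp\Big(\mathsf m(f)+\tfrac12(f,f)+\sum_r(f,\phi_r)\Big)\av{F_{\tau'}}+O\big(e^{-n^{1/10}}\big).
\]
\end{lemma}
\begin{proof}
(i) We may assume that $J$ contains the supports of the $\phi_r$. Let $W_0$ be obtained from $W$ by replacing $\log|\tau_r-t|$ with $\log\max(|\tau_r-t|,n^{-4})$. Then $W\le2W_0\prod_j(1+u(t_j))$, where $u$ is the sum of the functions $(n^4|t-\tau_r|)^{\Re\omega_r}\mathbf 1_{|t-\tau_r|<n^{-4}}$ over those $r$ with $\Re\omega_r<0$. Fix $p>1$ with $p\Re\omega_r>-1$ for all $r$. Conditioning on one point at a time, Lemma \ref{apriori}(iii) gives
\[
\Big\langle\prod_j(1+u(t_j))^p\Big\rangle\le C(1+Cn^2n^{-4})^n\le C .
\]
By H\"older's inequality it is enough to estimate a fixed power of $W_0$.

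If $|h|\le D$ on $J$ and $\|\nu\|_{20}\le D$, then $\log W_0\le D\log^Cn$, because the regularized $\phi_r$ have total variation $O(\log n)$. Sum over dyadic $D\ge n^{1/10}$, using \eqref{circtail} on the circle and Proposition \ref{rigid} on the line. This gives a bound $\exp(-cn^{3/25})$. On the line there remains the complement of $\Omega(J,n^{4/5})$, of probability at most $e^{-cn}$. By Lemma \ref{apriori}(ii) with $R=n^{0.55}$, we have $\log W_0\le n^{5/6}$ except on an event of probability $\exp(-cn^{1.1})$, and always $\log W_0\le n\log^Cn$. Both bounds follow.

(ii) Let $\Omega=\Omega(J,2n^{1/10})$. For every $G\ge0$, Lemma \ref{transport} with $k=20$ gives
\begin{equation}\label{CM}
\av{Ge^{\nu(f)};T\Omega}=(1+o(1))\,e^{\mathsf m(f)+\frac12(f,f)}\av{G\circ T;\Omega}.
\end{equation}
The set $T\Omega$ contains an event $\Omega(J',n^{1/10})$ defined with a larger window and a smaller $S$. So by (i) the restrictions to $\Omega$ and $T\Omega$ can be removed when convenient.

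Take $G=F_\tau$. Let $\tilde\phi_r$ be $\phi_r$ with $\tau_r$ replaced by $\tau_r'$. The singularities of $\phi_r\circ T$ and $\tilde\phi_r$ cancel, and $n(\phi_r\circ T-\tilde\phi_r)$ has $C^{20}$ norm at most $\log^Cn$. Hence on $\Omega$,
\[
\nu(\phi_r)\circ T-\nu(\tilde\phi_r)=n\int(\phi_r\circ T-\tilde\phi_r)\,dt+o(1)=-\int\phi_r\,(\rho X)'\,dx+o(1)=(f,\phi_r)+o(1),
\]
where $\rho=1$ and $x=t$ on the circle. This proves (ii).
\end{proof}

\subsection{Exact comparison of local weights}

\begin{definition}
A sequence of weights $W\ge0$ is \emph{neutral} for a model if, under the tilted law $W\,d\P/\av W$, each event $\Omega(J,n^{1/10})$ has probability tending to one, and the average of $e^{\nu(f)}$ tends to $e^{\mathsf m(f)+\frac12(f,f)}$ uniformly on $C^{46}$-bounded sets of test functions.
\end{definition}

Under a neutral tilt $\|\nu\|_{50}$ is tight, by \eqref{series}. So $\nu$ converges in law, in the norm $\|\cdot\|_{60}$, to the Gaussian field with mean $\mathsf m$ and covariance $(\cdot,\cdot)$. We denote its law by $\mathbb G_A$ or $\mathbb G_B$. By Lemma \ref{weights} with $m=0$, the weight $W=1$ is neutral.

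\begin{proof}[Proof of Theorem \ref{thmcont}]
Use Corollary \ref{swap} with $k=60$, $D=n^{1/10}$, $G=F_2=1$ and a large fixed $R$. Note that $D^{7/3}n^{-1/3}\to0$. We find that for each $\varepsilon$ there is $C$ with
\begin{equation}\label{contig}
\av F_A\le C\av F_B+\varepsilon\qquad\text{for all functions }0\le F\le1\text{ of }h|_I .
\end{equation}
The roles of the two models can be exchanged. The unlabelled points of the lifted circle have a density between $\frac12$ and $\frac32$ with respect to the C$\beta$E.
\end{proof}

\begin{proposition}\label{sharp}
Let $F\ge0$ be a function of $h|_I$ that is neutral for $B$. Let $G\ge0$ be a function of the labelled points of $A$ outside $J$ that is neutral for $A$. Both may depend on $n$. Then
\[
\liminf_{n\to\infty}\frac{\av{FG}_A}{\av G_A\av F_B}>0 .
\]
If $FG$ is also neutral for $A$, then this ratio tends to $1$.
\end{proposition}
\begin{proof}
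The first claim is Corollary \ref{swap} with $F_1=1$, $F_2=F$, $k=60$, $D=n^{1/10}$ and $R$ large and fixed.

For the second, fix a small $\varepsilon$ and then a large integer $K$, and put $\Lambda=K^{1/4}$. Let $\mathsf B$ be the Fourier multiplier $b(j/K)$ on $\R/\Z$. For a real trigonometric polynomial $\xi$ of degree at most $K$, define
\begin{gather*}
L_\xi=\exp\Big(-\frac\Lambda2\|\mathsf BH-\xi\|_{L^2}^2\Big),\qquad [H]_K^2=\sum_{j\in\Z}(1+|j|/K)^{-120}|\hat H_j|^2,\\
\mathcal G_\xi=\big\{\|\nu\|_{60}<\varepsilon^{-1/2},\ \ \|H-\xi\|_{-60}<\varepsilon,\ \ [H]_K^2<K^{9/8}\big\}.
\end{gather*}
In the norm $\|\cdot\|_{60}$, the function $L_\xi$ is bounded and continuous and the set $\mathcal G_\xi$ is open.

\emph{Step 1: choice of $\xi$.} Sample the field from $\mathbb G=\mathbb G_A$ or $\mathbb G_B$. Let $\xi=\mathsf BH+\Lambda^{-1/2}Z$, with $Z$ an independent standard Gaussian trigonometric polynomial of degree at most $K$. The conditional law of the field given $\xi$ is proportional to $L_\xi\,d\mathbb G$. Each $\hat H_j$ equals $\nu(f)$ for a function $f$ bounded in $H^1$, so its second moment is bounded uniformly in $j$. Hence $[H]_K^2$ has mean $O(K)$, and the mean of $\|H-\xi\|_{-60}^2$ tends to $0$ as $K\to\infty$. For large $K$ the field therefore lies in $\mathcal G_\xi$ with probability at least $1-C\varepsilon$. By Markov's inequality,
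\begin{equation}\label{posterior}
\int_{\mathcal G_\xi}L_\xi\,d\mathbb G\ge(1-\sqrt\varepsilon)\int L_\xi\,d\mathbb G
\end{equation}
for all $\xi$ outside a set of probability $C\sqrt\varepsilon$.

For a set $E$ of polynomials, the conditional probability of $\xi\in E$ is a bounded continuous function of $H$. Apply \eqref{contig} to it, in a window containing the support of $\psi$, and let $n\to\infty$. This gives $\P_A(\xi\in E)\le C\,\P_B(\xi\in E)+\frac12$, with $C$ independent of $K$, $\varepsilon$ and $E$. For small $\varepsilon$ there is thus a $\xi$ that satisfies \eqref{posterior} for both models. Fix it.

\emph{Step 2: gluing with the weight $L_\xi$.} Let $x,y\in\Omega':=\Omega(J,n^{1/10})\cap\mathcal G_\xi$. Then $\|U\|_{-60}<2\varepsilon$, and the lower bound in Proposition \ref{energy} is at least $-C\sqrt\varepsilon-o(1)$. By \eqref{linear}, $\mathsf BH_{\hat y}=\mathsf B(H_y+\chi U)+o(1)$ and $\mathsf BH_{\hat x}=\mathsf B(H_x-\chi U)+o(1)$. Hence
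\[
\log\frac{L_\xi(\hat x)L_\xi(\hat y)}{L_\xi(x)L_\xi(y)}=\Lambda\,Q_\kappa\big(\chi U,(1-\chi)U\big)+o(1),\qquad\kappa(t)=\sum_jb(j/K)^2e^{2\pi ijt}.
\]
Use \eqref{ims} once more. Its first term is nonnegative. The kernel $\kappa(t-s)\sin^2(\vartheta(t)-\vartheta(s))$ has derivatives of order $q$ bounded by $C_qK^{q-1}(1+K|t-s|)^{-2}$, with $|t-s|$ the distance on $\R/\Z$. Their $L^2$ norms are $O(K^{q-3/2})$. By Cauchy--Schwarz in Fourier space, the second term of \eqref{ims} is $O(K^{-3/2}[U]_K^2)$. The logarithm above is therefore at least $-CK^{-1/8}-o(1)$. Lemma \ref{four} now gives, exactly as in Corollary \ref{swap},
\[
\av{F_1GL_\xi;\Omega'}_A\av{F_2L_\xi;\Omega'}_B\le e^{C\sqrt\varepsilon+CK^{-1/8}+o(1)}\av{F_2GL_\xi}_A\av{F_1L_\xi}_B .
\]

\emph{Step 3.} Take $(F_1,F_2)=(F,1)$ and $(1,F)$. In each case the four weights are neutral. As $n\to\infty$, each normalized average on the right tends to the corresponding $\int L_\xi\,d\mathbb G>0$. By \eqref{posterior}, each one on the left has lower limit at least $(1-\sqrt\varepsilon)\int L_\xi\,d\mathbb G$. The Gaussian integrals cancel. So all limit points of the ratio in the statement, and of its inverse, are at most $(1-\sqrt\varepsilon)^{-2}e^{C\sqrt\varepsilon+CK^{-1/8}}$. Let $K\to\infty$ and then $\varepsilon\to0$.
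\end{proof}

\section{The Fisher--Hartwig formulas and the maximum}

From now on $B$ is the lifted circle.

\subsection{Proof of Theorem \ref{thmFH}}\label{secFH}

Let $A$ be either model and write $Z(\tau)=\av{F_\tau}_A$.

\begin{lemma}\label{neutral}
Suppose that $Z(\tau)\ge c$, and that there is $C$ such that $Z(\tau+a/n)\le CZ(\tau)$ for large $n$, for every bounded sequence $a\in\R^m$. Then $F_\tau$ is neutral.
\end{lemma}
\begin{proof}
The condition on $\Omega(J,n^{1/10})$ follows from Lemma \ref{weights}(i). Consider the convex function
\[
\Phi(f)=\log\frac{\av{F_\tau e^{\nu(f)}}}{Z(\tau)}-\mathsf m(f),\qquad\Phi(0)=0 .
\]
For $f$ bounded in $C^{46}$ we have $(f,\phi_r)=O(\|\phi_r\|_{L^1})\to0$ and $\tau'=\tau+O(1/n)$. By Lemma \ref{weights}(ii),
\begin{equation}\label{Phi}
e^{\Phi(f)}=e^{\frac12(f,f)}\,Z(\tau')/Z(\tau)+o(1).
\end{equation}
It remains to prove that $Z(\tau+a/n)/Z(\tau)\to1$ for every bounded sequence $a$.

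Points have zero capacity for the $H^{1/2}$ norm. So for each $\varepsilon>0$ there are smooth vector fields, supported in disjoint windows and equal to $1$ near the respective limits of the $\tau_r$, with $H^{1/2}$ norms as small as we like. Every such field is associated with a test function, and $(f,f)\le C\|X\|_{H^{1/2}}^2$. Taking a linear combination with bounded coefficients, we find $f$, bounded in $C^{46}$, with $(f,f)\le\varepsilon$ and $\tau'=\tau+a/n$. Put $s=\varepsilon^{-1/2}$. By convexity, \eqref{Phi} and the hypothesis,
\[
|\Phi(f)|\le s^{-1}\max_\pm\Phi(\pm sf)\le\sqrt\varepsilon\,\big(\tfrac12+\log(C+1)\big).
\]
Insert this in \eqref{Phi} and let $\varepsilon\to0$.
\end{proof}

Let $Z_r$ be the C$\beta$E average of $F_r$. By rotation invariance it does not depend on $\tau_r$, and $Z_r\ge1$ by Jensen's inequality. Since $\av{F_r}_B/Z_r\in[1-\eta,1+\eta]$, Lemma \ref{neutral} shows that each $F_r$ is neutral for $B$.

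\begin{proposition}\label{factor}
For every sequence $\tau$ converging to distinct points, $F_\tau$ is neutral for $A$, and all limit points of $Z(\tau)/\prod_rZ_r$ lie in $[(1-\eta)^m,(1+\eta)^m]$.
\end{proposition}
\begin{proof}
We use induction on $m$, the case $m=0$ being known. We apply Proposition \ref{sharp} with $F=F_m$ and $G=F_1\cdots F_{m-1}$. The weight $G$ is neutral by the induction hypothesis. So the assertion on the limit points holds for every sequence along which $F_\tau$ is neutral.

We first prove the upper bound for all sequences. We may assume $Z(\tau)\ge1$. Choose $\tau^*=\tau+a^*/n$ that maximizes, within a factor $1+1/n$, the function
\[
Z(\tau+a/n)\exp\big(-n^{-1/5}|a|\big),\qquad|a|\le n^{1/2}.
\]
By Lemma \ref{weights}(i), $|a^*|\le2n^{1/5+1/9}=o(n^{1/2})$. Hence $Z(\tau^*+a/n)\le(1+o(1))Z(\tau^*)$ for bounded $a$, and $Z(\tau)\le(1+o(1))Z(\tau^*)$. By Lemma \ref{neutral}, $F_{\tau^*}$ is neutral. So the upper bound holds at $\tau^*$, and therefore at $\tau$.

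Next, the first part of Proposition \ref{sharp} gives $Z(\tau)\ge c\prod_rZ_r$. Together with the upper bound at $\tau+a/n$, this is the hypothesis of Lemma \ref{neutral}. Thus $F_\tau$ is neutral, which completes the induction.
\end{proof}

Now let $w$ be as in Theorem \ref{thmFH}. On the circle, rotate so that no $\tau_r$ is $0$. On the line, let $\tau_r=\mu((-\infty,x_r])$ and multiply $w$ by a cutoff in $C_c^\infty(O)$ equal to $1$ on $S$. This changes $\av{e^{\nu(w)}}$ by $O(e^{-cn})$. Indeed, $\nu(w)$ changes only when some point is outside $S$, and then by at most $C\sum_jV_{\rm eff}(\lambda_j)$. The exponential moments of this sum are polynomially bounded by Lemma \ref{apriori}(ii). One concludes by H\"older's inequality, Lemma \ref{apriori}(i) and Lemma \ref{weights}(i).

The function $g=w-\sum_r\phi_r$ is smooth, with $\|g\|_{C^{46}}\le\log^Cn$. Lemma \ref{weights}(ii) gives
\[
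\av{e^{\nu(w)}}_A=(1+o(1))\,e^{\Gamma}Z(\tau'),\qquad\Gamma=\mathsf m(g)+\tfrac12(g,g)+(g,w-g),
\]
with $\tau'\to\tau$. The additive errors are negligible because $|\Gamma|\le\log^Cn$ and $Z(\tau')\ge c$. In Appendix \ref{appB} we show that
\begin{equation}\label{Gamma}
\Gamma=\mathcal S+\sum_r\frac{|\omega_r|^2}{2\beta}\log\frac2{\delta_r}+o(1),\qquad
\delta_r=\frac{\delta}{\rho(x_r)\sin\theta_r}\ \text{ (line)},\qquad\delta_r=2\pi\delta\ \text{ (circle)}.
\end{equation}
Apply this first to one singularity on the circle with $f=0$, where $\mathcal S=0$. Comparison with \eqref{morris} yields
\[
Z_r=\big(1+O(\eta)+o(1)\big)\,\Upsilon_n(\omega_r)\,(\pi\delta)^{|\omega_r|^2/2\beta}.
\]
In the general case, Proposition \ref{factor} then gives
\[
\av{e^{\nu(w)}}=\big(1+O(\eta)+o(1)\big)\,e^{\mathcal S}\prod_r\Upsilon_n(\omega_r)\Big(\frac{2\pi\delta}{\delta_r}\Big)^{|\omega_r|^2/2\beta},
\]
both on the line and for the C$\beta$E. The left side does not depend on $v$, so we may let $\eta\to0$. \qed

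\subsection{Proof of Theorem \ref{thmmax}}

For $\psi\in C_c^\infty(0,1)$ define the local field
\[
\cL^\psi(t)=\nu\big(\psi\log|t-\cdot|\big)+i\pi h(t).
\]
It is a function of the height on a window, and it is the same function in both models. On compact subsets of the interior of $\{\psi=1\}$ it differs from $\cL_n$ by at most $C\|\nu\|_{60}$ (on the line, provided all points lie in $S$). This error is tight. By \eqref{contig} it therefore suffices to prove the theorem for an arc $I$ of the circle. The upper bound follows from \eqref{cmn}.

Suppose that the lower bound fails. Then there are $p>0$ and $L=L_n\to\infty$, with $L\le\mathfrak m_n/4$, such that along a subsequence
\[
\P_{{\rm C}\beta{\rm E}}\big(\sup\nolimits_I\Re\alpha\cL_n\le\mathfrak m_n-2L\big)\ge p .
\]
Divide the circle into $q$ equal arcs shorter than $I$. By rotation invariance the same bound holds for each of them. Let $\varepsilon>0$. Inside the $r$-th arc choose smooth cutoffs $0\le\zeta_r\le1$ and $\psi_r$, with $\psi_r=1$ near the support of $\zeta_r$, so that the sets $\{\zeta_r=1\}$ cover a fraction $1-\varepsilon$ of the circle. Put
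\[
M_r=\sup_t\zeta_r(t)\big(\Re\alpha\cL^{\psi_r}(t)\big)_+,\qquad
E_r=\min\Big\{1,\Big(\frac{2(\mathfrak m_n-M_r)}L-1\Big)_+\Big\}.
\]
Thus $E_r=1$ if $M_r\le\mathfrak m_n-L$, and $E_r=0$ if $M_r\ge\mathfrak m_n-L/2$. In particular $\av{E_r}_B\ge p/3$ for large $n$.

We claim that any product of the $E_r$ whose average stays bounded below is neutral. Let $T$ be associated with a function $f$ bounded in $C^{46}$. Moving both the points and the argument $t$ by $T$ changes $h$ by $X(t)$, and changes each $\log|t-t_j|$ by $O(1/n)$. So $\cL^{\psi_r}$ changes by $O(1)$, uniformly near the support of $\zeta_r$. Also $\zeta_r$ changes by $O(1/n)$, while $\Re\alpha\cL^{\psi_r}\le Cn^{1/10}\log n$ on $\Omega(J,2n^{1/10})$, for a window $J$ containing all the supports. On this event we get $|M_r\circ T-M_r|\le C$, hence $|E_r\circ T-E_r|\le C/L\to0$. The claim follows from \eqref{CM} and Lemma \ref{weights}(i).

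Now apply Proposition \ref{sharp} repeatedly, with $A=B$, $F=E_r$ and $G=E_1\cdots E_{r-1}$. Its first part shows that $\av{E_1\cdots E_r}_B$ stays bounded below, so this product is neutral and the second part applies. We obtain
\[
\av{E_1\cdots E_q}_B=(1+o(1))\prod_r\av{E_r}_B\ge(1+o(1))(p/3)^q .
\]
On the other hand, suppose $E_1\cdots E_q>0$. Outside an event of vanishing probability, $\Re\alpha\cL_n\le\mathfrak m_n-L/4$ on all the sets $\{\zeta_r=1\}$. By \eqref{cmn}, with probability tending to one there is a point of the circle where $\Re\alpha\cL_n>\mathfrak m_n-L/4$. Given such a point, a uniform rotation moves it into one of those sets with probability at least $1-\varepsilon$. Therefore $\av{E_1\cdots E_q}_B\le2\varepsilon+o(1)$. Since $p$ and $q$ do not depend on $\varepsilon$, this is a contradiction. \qed

\appendix

\section{Proof of Lemma \ref{apriori}}\label{appA}

Part (i) is the large deviation bound for outliers \cite[Proposition 2.1]{BG}.

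Part (ii) is the usual concentration estimate (compare \cite{MMS}); we recall the argument. The density is proportional to
\[
\exp\Big(\frac\beta2\iint_{x\ne y}\log|x-y|\,d\nu\,d\nu-\beta n\sum_jV_{\rm eff}(\lambda_j)\Big).
\]
Its integral is at least $e^{-Cn}$, by Jensen's inequality with respect to $\mu^{\otimes n}$. Obtain $\tilde\nu$ from $\nu$ by spreading each point over a circle of radius $n^{-2}$ in $\mathbb C$. Let $\mathcal E=-\iint\log|z-z'|\,d\tilde\nu\,d\tilde\nu\ge0$. The logarithm is subharmonic and the potential of $\mu$ is Lipschitz, so the double integral above is at most $-\mathcal E+Cn\log n$. As $\int e^{-\beta nV_{\rm eff}/2}\le C$, we get
\[
\P\Big(\mathcal E+n\sum_jV_{\rm eff}(\lambda_j)>R^2\Big)\le e^{-\beta R^2/2+Cn\log n}.
\]
Extend a $1$-Lipschitz $f$ supported in $O$ to a compactly supported Lipschitz function on $\mathbb C$. Green's formula and Cauchy--Schwarz give $|\nu(f)|\le C(1+\sqrt{\mathcal E})$. The bound on $h$ follows by approximating a step function at the scale $\sqrt{R/n}$.

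For (iii), fix $t_0$ in the window and a small $r>0$. On $|t-t_0|\le r$ the conditional density has the form
\[
P(t)=\text{const}\cdot e^{nY(t)}\prod_{|t_j-t_0|<2r}|t-t_j|^\beta ,
\]
with $Y$ uniformly Lipschitz. Let $\mathsf c$ be the Cauchy density of scale $y=n^{-2}$. For $d=|t_0-t_j|$, Poisson's formula gives
\[
\int_{|s|\le r}\log\frac{|t_0+s-t_j|}d\,\mathsf c(s)\,ds\ge\frac12\log\Big(1+\frac{y^2}{d^2}\Big)-\int_{|s|>r}\log\Big(1+\frac{|s|}d\Big)\mathsf c(s)\,ds\ge-Cy\log n .
\]
The contribution of $nY$ is $O(ny\log n)$ as well. Hence $\int_{|s|\le r}\log\frac{P(t_0+s)}{P(t_0)}\,\mathsf c(s)\,ds\ge-o(1)$. By Jensen's inequality, $P(t_0)\le2\int_{|s|\le r}P(t_0+s)\mathsf c(s)\,ds\le Cn^2$. \qed

\section{Normalization constants}\label{appB}

We prove \eqref{Gamma}, starting with the line. Let $w^\delta$ be $w$ with each $x_r+i0$ replaced by $z_r=x_r+i\delta/\rho(x_r)$. Near $x_r$ put $s=\rho(x_r)(x_r-x)$, so that $\tau_r-t=s+a(s)$ with $a(s)=O(s^2)$. There, up to terms that are $o(1)$ in $C^1$,
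\[
g-w^\delta=\Re\omega_r\Big[\log\Big(1+\frac{a(s)}{s+i\delta}\Big)-\log\Big(1+\frac{a(s)}s\Big)\Big].
\]
The derivative of this function is bounded and tends to zero pointwise for $s\neq0$. Away from the $x_r$, the difference $g-w^\delta$ is $O(\delta)$ in $C^1$. So $(g-w^\delta)\circ\cos\to0$ in $H^1$, and in particular $\sum_k|(g-w^\delta)_k|\to0$. The coefficients of $w$, $w^\delta$ and $\log\rho$ are $O(1/k)$. Therefore
\[
\Gamma=\mathsf m(g)+(g,w)-\tfrac12(g,g)=\mathsf m(w^\delta)+(w^\delta,w)-\tfrac12(w^\delta,w^\delta)+o(1).
\]

For $\Im z>0$ and $k\ge1$, the $k$-th coefficient of $\log(z-\cdot)$ is $-2q(z)^k/k$, where $q(z)=z-\sqrt{z^2-1}$ and $|q|<1$. Moreover $q(x_r+i0)=e^{-i\theta_r}$ and $\log q(z_r)=-i\theta_r-\delta_r+O(\delta^2)$. Expand the three pairings. The terms coming from $f$ and from the smooth part of $\log\rho$ converge by dominated convergence. All the others are series $\sum_ku^k/k$ with $|u|<1$. They converge to the corresponding terms of $\mathcal S$ unless $u\to1$, and this happens only for the terms proportional to $|\omega_r|^2$. These give
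\[
\frac{|\omega_r|^2}\beta\sum_{k\ge1}\frac{e^{-k\delta_r}-\frac12e^{-2k\delta_r}}k+o(1)=\frac{|\omega_r|^2}{2\beta}\log\frac2{\delta_r}+o(1),
\]
and they are exactly the terms subtracted in the definition of $\mathcal S$.

On the circle, define $w^\delta$ by replacing $\tau_r$ with $\tau_r+i\delta$. Then $g-w^\delta=O(\delta)$ in $C^1$. The $k$-th Fourier coefficient of the $r$-th singular term is multiplied by $e^{-2\pi\delta|k|}$, and the same computation applies with $\delta_r=2\pi\delta$. \qed

\end{document}
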